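\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{titlesec}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\Ree}{Re}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\Pp}{\mathcal P}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\eps}{\varepsilon}
\titleformat{\section}[block]{\normalfont\Large\bfseries\filcenter}{\thesection}{1em}{}
\titleformat{\subsection}[block]{\normalfont\large\bfseries\filcenter}{\thesubsection}{1em}{}
\title{Contractive homomorphisms of the ball algebra\\ are completely bounded}
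\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\D$ be the Euclidean ball of $\CC^m$. We prove that every contractive homomorphism from the ball algebra $A(\D)$ into $\B(H)$ is completely bounded, with a bound depending only on $m$. Hence a commuting tuple that has the closed ball as a spectral set is jointly similar to a tuple with a normal boundary dilation, although it need not have such a dilation itself. The same holds for the unit ball of $\ell_1^m$, for the unit ball of every finite-dimensional subspace of $L_p$ with $1<p<\infty$, and for every bounded strongly pseudoconvex domain with smooth boundary.
\end{abstract}

\section{Introduction}
Let $\D\subset\CC^m$ be a bounded domain, and let $A(\D)$ be the algebra of functions continuous on $\overline\D$ and holomorphic in $\D$, with the supremum norm. A unital homomorphism $\pi:A(\D)\to\B(H)$ has a \emph{normal boundary dilation} if there is a unital $*$-representation $\tilde\pi$ of $C(\partial\D)$, on a Hilbert space containing $H$, such that
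\[
\pi(f)=P_H\tilde\pi(f)|_H\qquad\text{for all }f\in A(\D).
\]
Arveson \cite{Arv} proved that this happens exactly when $\pi$ is completely contractive. Paulsen \cite{Pa84} proved that $\pi$ is similar to such a homomorphism exactly when it is completely bounded, and that the similarity can then be chosen with condition number $\|\pi\|_\cb$.

Suppose that $\D$ is the unit ball of a normed space $E=(\CC^m,\|\cdot\|)$. Contractive unital homomorphisms then correspond to commuting tuples that satisfy von Neumann's inequality over $\D$. They all dilate on the disc and the bidisc, by the theorems of Sz.-Nagy and And\^o (see \cite{Pa02}), but not on the tridisc \cite{Par}. The homomorphisms modelled on Parrott's example turn each contractive linear map on $E^*$ into a contractive homomorphism of $A(\D)$; see \cite{Pa92,BM}. As a result,
\begin{equation}\label{eq:alpha}
\sup\{\|\pi\|_\cb:\|\pi\|\le1\}\ \ge\ \alpha(E):=\|\operatorname{id}:\operatorname{MIN}(E)\to\operatorname{MAX}(E)\|_\cb .
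\end{equation}
Ray \cite{Ray} recently found a continuum of new two-dimensional spaces with $\alpha(E)=1$, answering a question of Pisier; see also \cite{GMMR}. Such spaces are exceptional: $\alpha(E)>1$ for $\ell_2^2$ and in every dimension $m\ge3$ \cite[Chapter~3]{Pis}. Meyer \cite{Mey} found contractive homomorphisms that are not completely contractive on strongly pseudoconvex domains in several variables.

Homomorphisms of Parrott's type factor through finite-dimensional quotients. They are therefore completely bounded, and the obstruction they give disappears after a similarity. They leave the following question unanswered.
\begin{quote}
For which $\D$ is every contractive homomorphism of $A(\D)$ completely bounded?
\end{quote}
The closest earlier result that we know is due to Douglas and Paulsen \cite{DP}, who gave a positive answer for finitely connected plane domains with smooth boundary. We know of no earlier answer for the Euclidean ball in any dimension $m\ge2$. Our main result covers that case and many others.

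\begin{theorem}\label{thm:main}
Let $\D$ be one of the following:
\begin{enumerate}
\item[(a)] the unit ball of a finite-dimensional subspace of a complex $L_p$-space, where $1<p<\infty$, for example the Euclidean ball;
\item[(b)] the unit ball of $\ell_1^m$;
\item[(c)] a bounded strongly pseudoconvex domain with $C^\infty$ boundary.
\end{enumerate}
There is a constant $K=K(\D)$ such that $\|\pi\|_\cb\le K$ for every Hilbert space $H$ and every contractive homomorphism $\pi:A(\D)\to\B(H)$.
\end{theorem}

The theorems of Arveson and Paulsen quoted above give at once a dilation theorem.

\begin{corollary}
Let $\D$ be as in Theorem~\ref{thm:main} and let $\pi:A(\D)\to\B(H)$ be a contractive unital homomorphism. There is an invertible $X\in\B(H)$ with $\|X\|\|X^{-1}\|\le K$ such that $X\pi(\cdot)X^{-1}$ has a normal boundary dilation.
\end{corollary}

Applied to isometric homomorphisms, Theorem~\ref{thm:main} says that the norm of $A(\D)$ determines its operator algebra structure up to the factor $K$.

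Contractivity cannot be weakened to boundedness: on a ball, compose Pisier's counterexample for the disc algebra \cite{Pi97} with restriction to a complex line through the origin. The constant must depend on the dimension, by \eqref{eq:alpha} and the bound $\alpha(E)\ge\sqrt m/2$ \cite[Chapter~3]{Pis}. We do not determine its best value. Our method does not apply to polydiscs or to the balls of the spaces in \cite{Ray}, whose boundaries contain analytic discs.

We briefly describe the proof. Estimating the dyadic blocks of a polynomial one at a time loses a logarithm of the degree, as in the bounds of Bourgain \cite{Bou} and Hartz \cite{Har} for related problems. We instead attach to each block an operator function that is unitary on the boundary, and join these functions by feedback. Each of them is made of a constant unitary and two random scalar inner functions, so every contractive homomorphism sends the resulting cascade to a contraction. Nonconstant inner functions on the Euclidean ball are discontinuous when $m\ge2$, but random ones can be H\"older continuous in mean. This suffices to control the cascade uniformly in its length. Brouwer's theorem then lets us prescribe the Taylor coefficients of its corner.

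Several ingredients come from earlier work. The cascade is modelled on the Schur algorithm and uses Redheffer's star product \cite{Red}. The role of products of constant and diagonal matrices goes back to Blecher and Paulsen \cite{BP}. The random inner functions are a quantitative version of the constructions of Aleksandrov \cite{Ale} and L{\o}w \cite{Low}, and the atoms follow Coifman and Rochberg \cite{CR}.

Section~\ref{sec:prelim} introduces regular norms. Section~\ref{sec:main} proves Theorem~\ref{thm:regular}, which treats all of them. Section~\ref{sec:examples} gives examples and deduces Theorem~\ref{thm:main}. Appendices~\ref{app:leray} and~\ref{app:star} contain the facts we need about the Leray measure and the star product.

\section{Operator spaces and regular norms}\label{sec:prelim}
If $Y$ is a space of continuous functions on a compact set, we give $M_n(Y)$ the supremum norm $\|F\|_\infty$. For a linear map $u$ on $Y$, let $u^{(n)}$ be the map that applies $u$ to each entry, and put $\|u\|_\cb=\sup_n\|u^{(n)}\|$. If $u$ takes values in another space of continuous functions, then $\|u\|_\cb=\|u\|$ \cite[Chapter~3]{Pa02}. A contractive homomorphism sends $1$ to an orthogonal projection, so we may and shall assume that homomorphisms are unital.

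\begin{defn}[Regular space]
A complex normed space $E=(\CC^m,\|\cdot\|)$ with unit sphere $S$ is \emph{regular} if the following hold. For each $\zeta\in S$ there is exactly one $\nu_\zeta\in E^*$ with $\|\nu_\zeta\|=\nu_\zeta(\zeta)=1$, and there are $C,q\ge1$ such that
\begin{equation}\label{eq:regular}
\|\zeta+t(z-\zeta)\|\le1+C|t|^q\,|1-\nu_\zeta(z)|\qquad\text{for all }z,\zeta\in S,\ t\in\CC,\ |t|\ge1.
\end{equation}
\end{defn}

Until the end of Section~\ref{sec:main}, $E$ is a regular space with open unit ball $\D$, and $\Gamma$ is a finite group of linear isometries of $E$. Let $\A$ be the algebra of $\Gamma$-invariant functions in $A(\D)$. The group is needed only for $\ell_1^m$. The letter $C$, and the constants implicit in $\asymp$, depend only on $E$ and $\Gamma$; subscripts show any further dependence. Put $\kappa=1/q$, put $\D_N=(1+\frac1{2N})\D$ for real $N\ge1$, and let
\[
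\rho(z,\zeta)=\min_{\gamma\in\Gamma}\bigl(|1-\nu_\zeta(\gamma z)|+|1-\nu_{\gamma z}(\zeta)|\bigr)\qquad\text{for }z,\zeta\in S.
\]
This is symmetric because $\nu_{\gamma\zeta}\circ\gamma=\nu_\zeta$. A \emph{$t$-net} is a maximal subset of $S$ in which distinct points satisfy $\rho\ge t$.

\begin{lemma}\label{lem:geometry}
The following hold for all $z,\zeta,\xi\in S$ and $N\ge1$.
\begin{enumerate}
\item[(i)] $\rho(z,\zeta)\asymp\min_\gamma|1-\nu_\zeta(\gamma z)|$, and $\rho(z,\xi)\le C(\rho(z,\zeta)+\rho(\zeta,\xi))$.
\item[(ii)] Every $t$-net $(\xi_i)$ is finite, and $\sum_i(1+\rho(z,\xi_i)/t)^{-2m-1}\le C$.
\item[(iii)] If $f$ is an invariant holomorphic map from $\D_N$ to the unit ball of a Banach space, then $\|f(z)-f(\zeta)\|\le C(N\rho(z,\zeta))^\kappa$.
\item[(iv)] There is an invariant function $\chi_{N,\xi}$, holomorphic and without zeros near $\overline{\D_N}$, such that for $1\le r\le1+\frac1{2N}$,
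\[
C^{-1}(1+N\rho(z,\xi))^{-2}\le|\chi_{N,\xi}(rz)|\le C(1+N\rho(z,\xi))^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho_0(z,\zeta)=|1-\nu_\zeta(z)|$. By \eqref{eq:regular} and convexity,
\begin{equation}\label{eq:disc}
\|\zeta+t(z-\zeta)\|\le1+CR^q\rho_0(z,\zeta)\qquad\text{whenever }|t|\le R\text{ and }R\ge1.
\end{equation}

(i) For $|t|=1$, the vector $\xi+t(z-\xi)$ is the midpoint of $\zeta+2t(z-\zeta)$ and $\zeta+2(1-t)(\xi-\zeta)$. Bound its norm by \eqref{eq:disc}, apply $\nu_\xi$, and maximize over $t$. This gives
\[
\rho_0(z,\xi)\le C(\rho_0(z,\zeta)+\rho_0(\xi,\zeta)).
\]
The case $z=\zeta$ shows that $\rho_0$ is symmetric up to a constant. Both assertions follow.

(ii) Let $B(\xi,s)=\{x\in\overline\D:|1-\nu_\xi(x)|\le s\}$. For $w\in S$ and $0\le r\le1$ we have $|1-\nu_\xi(rw)|\asymp1-r+\rho_0(w,\xi)$. Let $s\ge t$, and consider the net points with $\rho_0(z,\xi_i)\le s$. By the proof of (i), there are constants $C_1,C_2,C_3\ge1$ such that the sets $B(\xi_i,t/C_1)$ are disjoint and
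\[
B(\xi_i,t/C_1)\subset B(z,C_2s)\subset B(\xi_i,C_3s).
\]
By convexity, the last set lies in the dilate of the first about $\xi_i$ with ratio $C_1C_3s/t$. Comparing volumes, we find at most $C(s/t)^{2m}$ such points. Apply this to each $\gamma z$ and sum over $s=2^jt$.

(iii) By invariance we may assume $\rho_0(z,\zeta)\le\rho(z,\zeta)$. Put $R=(4CN\rho(z,\zeta))^{-\kappa}$, with $C$ from \eqref{eq:disc}. If $R\le1$, the estimate is trivial. Otherwise $\zeta+t(z-\zeta)\in\D_N$ for $|t|<R$, and the Schwarz lemma gives $\|f(z)-f(\zeta)\|\le2/R$.

(iv) Put $\chi_{N,\xi}(x)=|\Gamma|^{-1}\sum_\gamma\bigl(1+N(1-\nu_\xi(\gamma x))\bigr)^{-1}$. On $\overline{\D_N}$ each denominator $w$ has real part at least $1/2$, so $\Ree(1/w)\ge1/(2|w|^2)$. At $x=rz$ we have $|w|\asymp1+N\rho_0(\gamma z,\xi)$. Now use (i).
\end{proof}

A polynomial of degree at most $4N$ is bounded on $\D_N$ by $e^2$ times its supremum on $\D$, so (iii) applies to such polynomials.

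Write $f=\sum_jf_j$ for the expansion of a holomorphic function into homogeneous polynomials. The next lemma is proved in Appendix~\ref{app:leray}.

\begin{lemma}\label{lem:leray}
There is a probability measure $\lambda$ on $S$ such that $\lambda\{\zeta:\rho(z,\zeta)\le t\}\le Ct^m$ for all $z\in S$ and $t>0$, and such that every polynomial $f$ satisfies
\begin{equation}\label{eq:leray}
f_j(z)=\binom{j+m-1}{m-1}\int_Sf(\zeta)\,\nu_\zeta(z)^j\,d\lambda(\zeta)\qquad\text{for all }j\ge0,\ z\in\CC^m.
\end{equation}
\end{lemma}

Fix a smooth function $v:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put
\[
V_kf=\sum_jv(2^{-k}j)f_j\quad\text{for }k\ge0,\qquad V_k=0\quad\text{for }k<0,\qquad W_k=V_k-V_{k-1}.
\]
There is a Schwartz function $\check v$ of integral $1$ such that
\begin{equation}\label{eq:conv}
V_kf(z)=\int_{\mathbb R}f(e^{it/2^k}z)\,\check v(t)\,dt\qquad\text{for all }k\ge0,\ f\in M_n(\A).
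\end{equation}
In particular, $\|V_kf\|_\infty\le C\|f\|_\infty$.

Let $\pi:\A\to\B(H)$ be a contractive homomorphism and let $0<r<1$. For a bounded, invariant, holomorphic operator function $F$ on $\D$, put
\[
\pi_r(F)=\sum_jr^j(\operatorname{id}\otimes\pi)(F_j).
\]
Expanding $F_j$ in an Auerbach basis of the invariant homogeneous polynomials of degree $j$ gives
\begin{equation}\label{eq:crude}
\|(\operatorname{id}\otimes\pi)(F_j)\|\le(j+1)^m\|F\|_\infty .
\end{equation}
So the series converges absolutely, and $\pi_r$ is linear, unital and multiplicative. It is contractive on scalar functions.

\begin{defn}[Admissible function]
An invariant function $F$ from $\overline\D$ to the contractions on a Hilbert space is \emph{admissible} if it is strongly continuous, is holomorphic in $\D$, and satisfies $\|\pi_r(F)\|\le1$ for all $\pi$ and $r$ as above.
\end{defn}

Constant contractions are admissible, and so are products and compressions of admissible functions.

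\section{Main results}\label{sec:main}
We use a parameter $0<\delta<1$, which will be fixed at the end. We begin by decomposing one dyadic block into atoms.

\begin{lemma}\label{lem:atoms}
Let $k\ge0$ and $N=2^k$. There are finitely many points $\xi_{k,i}\in S$ and invariant polynomials $f_{k,i}$ with the following properties.
\begin{enumerate}
\item[(i)] Each $f_{k,i}$ has degree at most $4N$. If $k\ge2$, it has no terms of degree at most $N/4$.
\item[(ii)] $\sum_i(1+N\rho(z,\xi_{k,i}))|f_{k,i}(z)|\le C$ for all $z\in S$.
\item[(iii)] $\|R-\sum_iR(\xi_{k,i})f_{k,i}\|_\infty\le C\delta^\kappa\|R\|_\infty$ for all $n$ and all $R\in W_k(M_n(\A))$.
\item[(iv)] $f_{k,i}=g_ih_i$, where $g_i,h_i$ are invariant and holomorphic in $\D_N$, and $\sum_i(|g_i|+|h_i|)\le C_\delta$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\mu_j)$ be the multiplier sequence of $V_{k+1}-V_{k-2}$. This operator is the identity on the range of $W_k$. Put
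\[
p(t)=\sum_j\mu_j\binom{j+m-1}{m-1}t^j,\qquad L(z,\zeta)=\frac1{|\Gamma|}\sum_\gamma p(\nu_\zeta(\gamma z)).
\]
By \eqref{eq:leray}, $R(z)=\int R(\zeta)L(z,\zeta)\,d\lambda(\zeta)$ for $R$ as in (iii).

For each integer $B\ge0$, the polynomial $(1-t)^Bp(t)$ has degree at most $4N+B$. Its coefficients are differences of order $B$ of those of $p$, and are bounded by $C_BN^{m-1-B}$ since $v$ is smooth. Hence
\[
|L(rz,\zeta)|\le C_BN^m(1+N\rho(z,\zeta))^{-B}\qquad\text{for }z,\zeta\in S,\ 1\le r\le1+\tfrac1{2N}.
\]
With Lemma~\ref{lem:leray} this gives, for every $B$ and the same $z$ and $r$,
\begin{equation}\label{eq:kernel}
\int_S(1+N\rho(z,\zeta))^B|L(rz,\zeta)|\,d\lambda(\zeta)\le C_B.
\end{equation}

Let $(\xi_{k,i})_i$ be a $\delta/N$-net, and partition $S$ into Borel sets $S_i$ with $\rho(\cdot,\xi_{k,i})<\delta/N$ on $S_i$. Put $f_{k,i}=\int_{S_i}L(\cdot,\zeta)\,d\lambda(\zeta)$. Then (i) holds. By \eqref{eq:kernel} and Lemma~\ref{lem:geometry}(i),
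\[
\sum_i(1+N\rho(z,\xi_{k,i}))^B|f_{k,i}(rz)|\le C_B,
\]
which contains (ii). For $\zeta\in S_i$, Lemma~\ref{lem:geometry}(iii) gives $\|R(\zeta)-R(\xi_{k,i})\|\le C\delta^\kappa\|R\|_\infty$, and (iii) follows from \eqref{eq:kernel}.

Finally, put $g_i=\chi_{N,\xi_{k,i}}^{2m+1}$ and $h_i=f_{k,i}/g_i$. On $\partial\D_N$, the bound in (iv) follows from Lemma~\ref{lem:geometry}(ii) and (iv) and the last display with $B=4m+2$. The maximum principle extends it to $\D_N$.
\end{proof}

\begin{defn}[Random inner function]
Let $(\Omega,\PP)$ be a probability space. A map $\phi:\overline\D\to L^\infty(\Omega)$ is a \emph{random inner function} if
\begin{itemize}
\item there are random elements $\phi_j$ of the closed unit ball of $\A$, each taking finitely many values, with $\sup_{z\in\overline\D}\EE|\phi_j(z)-\phi(z)|\to0$;
\item for each $z\in S$, we have $|\phi(z)|=1$ almost surely.
\end{itemize}
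\end{defn}

The multiplication operators $M_{\phi(z)}$ on $L^2(\Omega)$ then form an admissible function, which is unitary at every point of $S$. Indeed, $\pi_r(M_{\phi_j})$ is a direct sum of contractions. Moreover $M_{\phi_j(z)}\to M_{\phi(z)}$ strongly, uniformly in $z$. The Taylor coefficients therefore converge strongly, and \eqref{eq:crude} allows us to pass to the limit.

\begin{lemma}\label{lem:inner}
There is $\eta\in(0,\kappa/5]$, depending only on $E$ and $\Gamma$, with the following property. Let $N\ge1$, and let $g\in\A$ satisfy $\|g\|_\infty\le\frac12$ and $|g(z)-g(\zeta)|\le\frac12(N\rho(z,\zeta))^\kappa$ on $S$. Then there is a random inner function $\phi$ with $\EE\phi=g$ and
\[
\EE|\phi(z)-\phi(\zeta)|\le C(N\rho(z,\zeta))^{5\eta}\qquad\text{for all }z,\zeta\in S.
\]
\end{lemma}

\begin{proof}
We choose a small $\beta>0$ and then a large $\Lambda>1$ below. Put $N_j=\Lambda^jN$, let $(\zeta_{j,i})_i$ be a $1/N_j$-net, and put $\psi_{j,i}=\chi_{N_j,\zeta_{j,i}}^{2m+3}$. Let $\omega_{j,i}$ be independent and uniformly distributed on the fourth roots of unity. Define a martingale by
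\[
\phi_0=g,\qquad w_j=1-|\phi_j|,\qquad \Delta_j=\beta\sum_i\omega_{j,i}\,w_j(\zeta_{j,i})\,\psi_{j,i},\qquad\phi_{j+1}=\phi_j+\Delta_j .
\]
We claim that, for every outcome and all $z,\zeta\in S$,
\begin{equation}\label{eq:relative}
w_j(z)>0,\qquad|\phi_j(z)-\phi_j(\zeta)|\le w_j(z)\,(N_j\rho(z,\zeta))^\kappa .
\end{equation}
This holds for $j=0$. Assume it for $j$. Then $w_j(\zeta)\le w_j(z)\bigl(1+(N_j\rho(z,\zeta))^\kappa\bigr)$, so Lemma~\ref{lem:geometry}(ii) gives
\begin{equation}\label{eq:weighted}
\sum_iw_j(\zeta_{j,i})\,(1+N_j\rho(z,\zeta_{j,i}))^{-2m-2}\le Cw_j(z).
\end{equation}
We can therefore fix $\beta$ so that $|\Delta_j|\le w_j/2$ on $S$. Then $w_{j+1}\ge w_j/2>0$.

Put $s=N_j\rho(z,\zeta)$. If $s\le1$, then Lemma~\ref{lem:geometry}(i), (iii) and (iv) give
\[
|\psi_{j,i}(z)-\psi_{j,i}(\zeta)|\le Cs^\kappa(1+N_j\rho(z,\zeta_{j,i}))^{-2m-2},
\]
so $|\Delta_j(z)-\Delta_j(\zeta)|\le Cw_j(z)s^\kappa$ by \eqref{eq:weighted}. If $s>1$, the same difference is at most $(w_j(z)+w_j(\zeta))/2\le\frac32w_j(z)s^\kappa$. In both cases $|\phi_{j+1}(z)-\phi_{j+1}(\zeta)|\le Cw_{j+1}(z)s^\kappa$, with $C$ independent of $\Lambda$. Taking $\Lambda^\kappa\ge C$ proves the claim.

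Next we show that $w_j$ decays. Fix $z\in S$, write $\phi_j(z)=e^{i\vartheta}|\phi_j(z)|$, and put $t=\Ree(e^{-i\vartheta}\Delta_j(z))/w_j(z)$. Then $|t|\le1/2$ and $w_{j+1}(z)\le w_j(z)(1-t)$. Conditionally on the past, $t$ has mean zero and second moment
\[
\frac{\beta^2}{2w_j(z)^2}\sum_iw_j(\zeta_{j,i})^2|\psi_{j,i}(z)|^2 .
\]
This is at least $1/C$. Indeed, some net point satisfies $N_j\rho(z,\zeta_{j,i})<1$, and for it $w_j(z)\le2w_j(\zeta_{j,i})$ and $|\psi_{j,i}(z)|\ge1/C$. Since $\sqrt{1-t}\le1-t/2-t^2/16$ for $|t|\le1/2$, there is $\theta<1$, depending only on $E$ and $\Gamma$, with
\[
\EE w_j(z)\le\EE\sqrt{w_j(z)}\le\theta^j .
\]
Thus $\EE|\Delta_j|\le\theta^j$ on $S$, and on $\overline\D$ by the maximum principle. So $\phi_j$ converges to a random inner function $\phi$ with mean $g$. By \eqref{eq:relative},
\[
\EE|\phi(z)-\phi(\zeta)|\le C\theta^j+(\Lambda^jN\rho(z,\zeta))^\kappa\qquad\text{for all }j\ge0.
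\]
If $N\rho(z,\zeta)\le1$, choose $j$ with $\Lambda^j\asymp(N\rho(z,\zeta))^{-1/2}$. Otherwise use the trivial bound $2$.
\end{proof}

We now realize any small combination of the atoms as a corner of an admissible function that is unitary on $S$. Property (iii) below is a substitute for norm continuity.

\begin{prop}\label{prop:section}
There are $\beta_\delta>0$ and probability spaces $\Omega_k$, $k\ge0$, with the following property. Let $\Pp$ be a Hilbert space, and let $X=(X_i)$ be operators on $\Pp$ of norm at most $1/2$, indexed like the atoms $f_{k,i}$. One can assign to $X$ an admissible function $\Sigma_X$, acting on $\Pp\otimes L^2(\Omega_k)$ and unitary on $S$, so that the following hold.
\begin{enumerate}
\item[(i)] The compression of $\Sigma_X$ to $\Pp=\Pp\otimes1$ is $Z=\beta_\delta\sum_iX_if_{k,i}$. The norms $\|Z\|_\infty$ and $\|\pi_r(Z)\|$ are at most $\max_i\|X_i\|$.
\item[(ii)] $\|\Sigma_X-\Sigma_{X'}\|_\infty\le C\max_i\|X_i-X_i'\|$. Conjugating every $X_i$ by a unitary $J$ conjugates $\Sigma_X$ by $J\otimes I$.
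\item[(iii)] For all $z,\zeta\in S$ there is an orthogonal projection $Q$ on $L^2(\Omega_k)$ with $Q1=0$ such that
\[
\sup_{w\in S}\|[\Sigma_X(w),Q]\|+\|Q^\perp(\Sigma_X(z)-\Sigma_X(\zeta))Q^\perp\|\le C\delta^{1/5}(2^k\rho(z,\zeta))^\eta .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma_i$ be independent symmetric signs. By Lemmas~\ref{lem:atoms}(iv) and~\ref{lem:geometry}(iii), there is $\beta>0$, depending on $\delta$ but not on $k$, such that $\beta\sum_i\sigma_ig_i$ and $\beta\sum_i\sigma_ih_i$ always satisfy the hypotheses of Lemma~\ref{lem:inner} with $N=2^k$. Apply that lemma to both functions, for each choice of signs. Then, on an independent event of probability $1-\delta$, replace both results by the constant $1$. We obtain random inner functions $\phi,\psi$ on a probability space $\Omega'$ with
\[
\EE(\sigma_i\phi)=\delta\beta g_i,\qquad\EE(\sigma_i\psi)=\delta\beta h_i,
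\]
\begin{equation}\label{eq:diluted}
\EE\bigl(|\phi(z)-\phi(\zeta)|+|\psi(z)-\psi(\zeta)|\bigr)\le C\delta(2^k\rho(z,\zeta))^{5\eta}.
\end{equation}
Adjoin one more independent sign $\sigma$ to obtain $\Omega_k$, so that $L^2(\Omega_k)=L^2(\Omega')\oplus\sigma L^2(\Omega')$. Write $P_f$ for the projection onto $\CC f$. Define
\[
\mathbf X=\sum_iX_i\otimes P_{\sigma_i},\qquad
U=\begin{pmatrix}\mathbf X&(I-\mathbf X\mathbf X^*)^{1/2}\\(I-\mathbf X^*\mathbf X)^{1/2}&-\mathbf X^*\end{pmatrix},\qquad
\Sigma_X=M_\psi UM_\phi .
\]
Since $U$ is a constant unitary, $\Sigma_X$ is admissible and unitary on $S$. Its compression to $\Pp\otimes1$ equals that of $M_\psi\mathbf XM_\phi$, namely $\sum_iX_i\,\EE(\sigma_i\phi)\,\EE(\sigma_i\psi)$. As $\|\mathbf X\|=\max_i\|X_i\|$, this proves (i) with $\beta_\delta=(\delta\beta)^2$. Part (ii) follows from the binomial series for the square roots.

For (iii), let $s^5$ be the left side of \eqref{eq:diluted}. It suffices to obtain the bound $Cs$. If $s=0$ or $s\ge1/2$, take $Q=0$. Otherwise consider the event
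\[
B=\{|\phi(z)-\phi(\zeta)|+|\psi(z)-\psi(\zeta)|>s\},\qquad\PP(B)\le s^4,
\]
and let $Q_0$ be multiplication by $1_B$. Then $\|Q_0^\perp(\Sigma_X(z)-\Sigma_X(\zeta))Q_0^\perp\|\le2s$.

Let $P$ be the projection onto the span of all $\sigma_i$ and $\sigma\sigma_i$. We have $U-M_\sigma=P(U-M_\sigma)P$. On the range of $P$, Khintchine's inequality gives $\|f\|_4\le C\|f\|_2$, so $\|Q_0P\|\le C\,\PP(B)^{1/4}\le Cs$. Since $Q_0$ commutes with multiplication operators,
\[
\|[\Sigma_X(w),Q_0]\|=\|[U-M_\sigma,Q_0]\|\le Cs\qquad\text{for all }w\in S.
\]
It remains to arrange that $Q1=0$. If $\PP(B)=0$, take $Q=Q_0=0$. Otherwise take $Q=Q_0-P_{1_B}+P_{1_B-\PP(B)}$. This is an orthogonal projection with $Q1=0$ and $\|Q-Q_0\|=\PP(B)^{1/2}\le s$.
\end{proof}

\subsection{H\"older continuity of the cascade}
Fix $n\ge1$. Let $L^2_0$ denote the functions of mean zero in $L^2$, and put
\[
\Pp_0=\CC^n,\qquad\Pp_{k+1}=\Pp_k\otimes L^2_0(\Omega_k),\qquad\text{so that}\quad\Pp_k\otimes L^2(\Omega_k)=\Pp_k\oplus\Pp_{k+1}.
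\]
Suppose we are given matrices $Y_{k,i}\in M_n$ of norm at most $1/2$. Using the star product of Appendix~\ref{app:star}, we define functions $\Theta_k$, acting on $\CC^n\oplus\Pp_k$, by
\[
\Theta_0=\begin{pmatrix}0&I\\I&0\end{pmatrix},\qquad
\Theta_k=\begin{pmatrix}a_k&b_k\\c_k&d_k\end{pmatrix},\qquad
\Theta_{k+1}=\Theta_k\star\Sigma_k .
\]
Here $\Sigma_k$ is the function that Proposition~\ref{prop:section} assigns to the operators
\begin{equation}\label{eq:X}
X_{k,i}=b_k(\xi_{k,i})^*\,Y_{k,i}\,c_k(\xi_{k,i})^*\in\B(\Pp_k).
\end{equation}
The inverse in the star product is given by a uniformly convergent Neumann series, and $\pi_r$ is multiplicative. Hence $\pi_r(\Theta_{k+1})=\pi_r(\Theta_k)\star\pi_r(\Sigma_k)$. By Proposition~\ref{prop:section}(i) and Lemma~\ref{lem:star}(i), every $\Theta_k$ is admissible and is unitary on $S$.

For an operator function $f$ on $S$, let $[f]_k$ be the least constant such that
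\[
\|f(z)-f(\zeta)\|\le[f]_k\,(2^k\rho(z,\zeta))^\eta\qquad\text{for all }z,\zeta\in S.
\]
The entry $d_k$ need not be norm continuous on $S$. The next result controls the other three.

\begin{prop}\label{prop:holder}
There is $\eps_0\in(0,1/2]$, depending only on $E$ and $\Gamma$, such that if all $\|Y_{k,i}\|\le\eps_0$, then
\[
[a_k]_k+[b_k]_k+[c_k]_k\le C\delta^{1/5}\qquad\text{for all }k\ge0.
\]
\end{prop}

\begin{proof}
Fix $k$ and $z,\zeta\in S$, and put $s_j=\delta^{1/5}(2^j\rho(z,\zeta))^\eta$. For $0\le j\le k$, let
\[
\Xi_j=\Theta_0\star\Sigma_0(z)\star\cdots\star\Sigma_{j-1}(z)\star\Sigma_j(\zeta)\star\cdots\star\Sigma_{k-1}(\zeta),
\]
with the products taken from left to right. Thus $\Xi_k=\Theta_k(z)$ and $\Xi_0=\Theta_k(\zeta)$. It suffices to show that the first block row and the first block column of $\Xi_{j+1}-\Xi_j$ have norm at most
\begin{equation}\label{eq:hybrid}
C(k-j)\,2^{(k-j)\eta/4}s_j,
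\end{equation}
because the sum of these numbers over $j<k$ is at most $Cs_k$.

Fix $j<k$, and let $Q$ be the projection on $L^2(\Omega_j)$ given by Proposition~\ref{prop:section}(iii). We let $Q$ act on every space with a tensor factor $L^2(\Omega_j)$ or $L^2_0(\Omega_j)$ through that factor. We let it act as zero on $\CC^n$ and on $\Pp_j$. These conventions are consistent because $Q1=0$. With $J=I-2Q$, every operator $G$ satisfies $\|G-JGJ\|=2\|[G,Q]\|$.

We first show that $Q$ almost commutes with all the later factors. For $l\ge j$, put
\[
x_l=\sup_{w\in S}\|[\Theta_l(w),Q]\|,\qquad y_l=\sup_{w\in S}\|[\Sigma_l(w),Q]\| .
\]
Then $x_j=0$ and $y_j\le Cs_j$. Since $J\Theta_{l+1}J=(J\Theta_lJ)\star(J\Sigma_lJ)$, Lemma~\ref{lem:star}(ii) gives
\[
x_{l+1}\le(1-\eps_0)^{-2}x_l+9y_l .
\]
Let $l>j$. As $Q$ vanishes on $\CC^n$, we have $\|b_l(w)Q\|\le x_l$ and $\|Qc_l(w)\|\le x_l$ for $w\in S$. By \eqref{eq:X}, $\|[X_{l,i},Q]\|\le2\eps_0x_l$. Proposition~\ref{prop:section}(ii) now gives $y_l\le C_0\eps_0x_l$ for a constant $C_0$ independent of $\delta$ and $n$. Choose $\eps_0$ so that
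\[
(1-\eps_0)^{-2}+9C_0\eps_0\le2^{\eta/4}.
\]
Then $y_l\le C2^{(l-j)\eta/4}s_j$ for all $l\ge j$.

In both $\Xi_j$ and $\Xi_{j+1}$, replace each factor $G=\Sigma_l(\cdot)$ with $l\ge j$ by
\[
\tfrac12(G+JGJ)=QGQ+Q^\perp GQ^\perp .
\]
The new factor is a contraction within distance $y_l$ of $G$, and its upper left corner still has norm at most $\eps_0$. By Lemma~\ref{lem:star}(ii), each of the two products changes by at most $9\sum_{l=j}^{k-1}2^{(k-1-l)\eta/4}y_l$. This is bounded by \eqref{eq:hybrid}.

The two new products commute with $Q$. Their first block rows and columns are therefore those of their restrictions to $\ker Q\supset\CC^n$. These restrictions are the star products of the restricted factors. The restricted factors agree except at index $j$, where they differ by at most $Cs_j$, by Proposition~\ref{prop:section}(iii). One more application of Lemma~\ref{lem:star}(ii) gives \eqref{eq:hybrid}.
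\end{proof}

\subsection{Interpolation and complete boundedness on the ball}

\begin{theorem}\label{thm:regular}
There is a constant $K$, depending only on $E$ and $\Gamma$, with the following property. Let $F\in M_n(\A)$ satisfy $\|F\|_\infty\le1/K$, and let $M\ge0$ be an integer. Then there is an admissible $a\in M_n(\A)$ whose Taylor series agrees with that of $F$ up to degree $2^M$. Consequently, every contractive homomorphism $\pi:\A\to\B(H)$ satisfies $\|\pi\|_\cb\le K$.
\end{theorem}

\begin{proof}
Let $0<\eps\le\min\{1/4,\eps_0\beta_\delta/2\}$. We shall fix $\delta$ first and $\eps$ afterwards. No constant $C$ below depends on $\delta$, $\eps$, $n$ or $M$. Consider
\[
\mathcal R=\bigl\{(R_0,\dots,R_M):R_k\in W_k(M_n(\A)),\ \|R_k\|_\infty\le\eps\bigr\}.
\]
This is a compact convex subset of a finite-dimensional space. Fix a continuous function $\tau:[0,1]\to[0,1]$ that equals $1$ on $[0,1/4]$ and $0$ on $[1/2,1]$.

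Given a point of $\mathcal R$, construct $\Theta_0,\dots,\Theta_{M+1}$ recursively, taking $\tau_k=\tau(\|a_k\|_\infty)$ and
\[
Y_{k,i}=\tau_k\,\beta_\delta^{-1}\bigl[(I-a_ka_k^*)^{-1}R_k\,(I-a_k^*a_k)^{-1}\bigr](\xi_{k,i}).
\]
We read this as zero when $\tau_k=0$. Then $\|Y_{k,i}\|\le2\eps/\beta_\delta\le\eps_0$, so Proposition~\ref{prop:holder} applies. By Proposition~\ref{prop:section}(ii) and Lemma~\ref{lem:star}(ii), each $\Theta_k$ depends continuously on the point of $\mathcal R$, in the supremum norm. We shall estimate the errors
\[
e_k=a_{k+1}-a_k-\tau_kR_k\in M_n(\A),\qquad e=\sum_{k=0}^Me_k .
\]

The upper left corner of $\Sigma_k$ is $Z_k=\sum_iZ_{k,i}f_{k,i}$, where $Z_{k,i}=\beta_\delta X_{k,i}$ has norm at most $2\eps$. Lemmas~\ref{lem:atoms} and~\ref{lem:geometry}(iii) give $\|Z_k\|_\infty+[Z_k]_k\le C\eps$. By \eqref{eq:corner}, $e_k=e_k'+e_k''$, where
\begin{equation}\label{eq:errors}
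e_k'=b_kZ_kc_k-\tau_kR_k,\qquad e_k''=b_kZ_kd_kZ_k(I-d_kZ_k)^{-1}c_k .
\end{equation}
Since $\Theta_k$ is unitary on $S$, we have $b_kb_k^*=I-a_ka_k^*$ and $c_k^*c_k=I-a_k^*a_k$ there. Hence
\[
b_k(\xi_{k,i})\,Z_{k,i}\,c_k(\xi_{k,i})=\tau_kR_k(\xi_{k,i}).
\]
For $z\in S$, Proposition~\ref{prop:holder} and Lemma~\ref{lem:atoms}(ii) and (iii) therefore give
\[
\|e_k'(z)\|\le C\eps\delta^{1/5}\sum_i(2^k\rho(z,\xi_{k,i}))^\eta|f_{k,i}(z)|+C\eps\delta^\kappa\le C\eps\delta^\eta .
\]
We also have $[e_k']_k\le C\eps$ and $\|e_k''\|_\infty\le C\eps^2$. Writing $e_k''=a_{k+1}-a_k-b_kZ_kc_k$, we see that $[e_k'']_k\le C$.

Because $\rho(e^{it}z,z)\le2|t|$, formula \eqref{eq:conv} gives $\|f-V_lf\|_\infty\le C2^{(k-l)\eta}[f]_k$ for $f\in M_n(\A)$ and $l\ge0$. Put $\mu=\delta^{3\eta/4}+\eps^{1/2}$. Using $\min\{x,y\}\le x^{3/4}y^{1/4}$, we obtain
\[
\|e_k\|_\infty\le C\mu\eps,\qquad\|e_k-V_le_k\|_\infty\le C\mu\eps\,2^{(k-l)\eta/4}\quad\text{for }l\ge k.
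\]
By \eqref{eq:errors} and Lemma~\ref{lem:atoms}(i), $V_le_k=0$ for $k\ge l+3$. Summing a geometric series, we find a constant $C_1$ such that
\begin{equation}\label{eq:small}
\Bigl\|V_le-\sum_{k\le l}e_k\Bigr\|_\infty\le C_1\mu\eps,\qquad\|W_le\|_\infty\le C_1\mu\eps\qquad\text{for }0\le l\le M.
\end{equation}
Here the second estimate follows from the first, used at $l$ and $l-1$, and the bound on $e_l$. Now fix $\delta$, and then $\eps$, so that $C_1\mu\le1/2$. Choose $K\ge1$ so that $\|F\|_\infty\le1/K$ implies $\|V_lF\|_\infty\le\eps/4$ for all $l$. These choices depend only on $E$ and $\Gamma$.

By \eqref{eq:small}, the continuous map
\[
(R_l)_{l=0}^M\longmapsto\bigl(W_l(F-e)\bigr)_{l=0}^M
\]
sends $\mathcal R$ into itself. It has a fixed point by Brouwer's theorem. We claim that at this fixed point all $\tau_k$ equal $1$. We have $\tau_0=1$ because $a_0=0$. If $\tau_0=\dots=\tau_l=1$, then
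\begin{equation}\label{eq:partial}
a_{l+1}=\sum_{k\le l}(R_k+e_k)=V_lF-V_le+\sum_{k\le l}e_k .
\end{equation}
So $\|a_{l+1}\|_\infty\le\eps\le1/4$ by \eqref{eq:small}, which gives $\tau_{l+1}=1$ and proves the claim.

With $l=M$, formula \eqref{eq:partial} reads $a_{M+1}=V_MF+(e-V_Me)$. Thus $a=a_{M+1}$ agrees with $F$ up to degree $2^M$. It is admissible, being a corner of $\Theta_{M+1}$.

Finally, let $\pi$ be a contractive homomorphism and let $0<r<1$. By \eqref{eq:crude},
\[
\|\pi_r(F)\|\le\|\pi_r(a)\|+\|\pi_r(F-a)\|\le1+2\sum_{j>2^M}r^j(j+1)^m .
\]
Let $M\to\infty$ and then $r\to1$. Since $\pi_r(F)=\pi^{(n)}(F(r\,\cdot))$, we obtain $\|\pi^{(n)}(F)\|\le1$. Hence $\|\pi\|_\cb\le K$.
\end{proof}

\section{\texorpdfstring{Subspaces of $L_p$}{Subspaces of Lp} and strongly pseudoconvex domains}\label{sec:examples}

\begin{lemma}\label{lem:examples}
A finite-dimensional complex normed space $E$ is regular in each of the following cases:
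\begin{enumerate}
\item[(i)] $E$ is a subspace of $L_p$, where $1<p<\infty$;
\item[(ii)] away from $0$, the square of the norm is of class $C^2$ and has positive definite real Hessian.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the norm is differentiable away from $0$, so $\nu_\zeta$ is unique. Take $p=2$ in case (ii). For $\zeta\in S$ and $x\in E$, put
\[
D_\zeta(x)=\|\zeta+x\|^p-1-p\Ree\nu_\zeta(x).
\]
In case (ii) the Hessian is homogeneous of degree zero, so Taylor's formula gives $D_\zeta(x)\asymp\|x\|^2$. In case (i) we integrate the scalar estimate
\[
|u+w|^p-|u|^p-p|u|^{p-2}\Ree(\bar uw)\asymp|w|^2(|u|+|w|)^{p-2}\qquad(u,w\in\CC).
\]
To check it, reduce by homogeneity to $u=1$ and examine $w\to0$ and $w\to\infty$. It gives $D_\zeta(x)\asymp\int|x|^2(|\zeta|+|x|)^{p-2}$.

In both cases, $D_\zeta(tx)\le C|t|^qD_\zeta(x)$ for complex $|t|\ge1$, where $q=\max\{2,p\}$. For $z\in S$ we have $D_\zeta(z-\zeta)=p\Ree(1-\nu_\zeta(z))$. Therefore
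\[
\|\zeta+t(z-\zeta)\|^p\le1+p\,(|t|+C|t|^q)\,|1-\nu_\zeta(z)|,
\]
which implies \eqref{eq:regular}.
\end{proof}

To pass to strongly pseudoconvex domains we use two known theorems. A domain is \emph{strongly convex} if it is convex and has a defining function with positive definite real Hessian near its boundary.

\begin{prop}\label{prop:FH}
Let $G\subset\CC^m$ be a bounded strongly pseudoconvex domain with $C^\infty$ boundary.
\begin{enumerate}
\item[(i)] \emph{(Forn\ae ss \cite{For})} There are a neighbourhood $U$ of $\overline G$, a proper holomorphic embedding $\iota:U\to\CC^d$, and a bounded strongly convex domain $G'\subset\CC^d$ with $C^\infty$ boundary, such that $\iota^{-1}(G')=G$ and $\iota(U)$ meets $\partial G'$ transversally.
\item[(ii)] \emph{(Henkin \cite{Hen})} Let $Y$ be a closed complex submanifold of a neighbourhood of $\overline G$ that meets $\partial G$ transversally. Then there is a bounded linear extension operator $A(Y\cap G)\to A(G)$.
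\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Case (a) follows from Lemma~\ref{lem:examples}(i) and Theorem~\ref{thm:regular}, with $\Gamma$ trivial.

For (b), take $E=\ell_2^m$ and let $\Gamma=\{\pm1\}^m$ act by changing signs. The map $f\mapsto f(z_1^2,\dots,z_m^2)$ is a completely isometric isomorphism from the algebra of the $\ell_1^m$ ball onto $\A$. So Theorem~\ref{thm:regular} applies.

For (c), write $G$ for the domain and take $\iota,U,G'$ as in Proposition~\ref{prop:FH}(i). We may assume $0\in G'$. We first realize $G'$ as an affine slice of a regular ball.

There is a smooth function $\varrho$ on $\CC^d$, with positive definite Hessian everywhere, such that $G'=\{\varrho<1\}$ and $\varrho(z)=M_1|z|^2-M_2$ for large $|z|$. For example, take a regularized maximum of the squared Minkowski gauge of $G'$, the function $\frac12+t|z|^2$, and the function $M_1|z|^2-M_2$. Here $t>0$ is small, $M_1$ is large, and $M_2$ is much larger. For $s>0$ and $z_0\ne0$, put
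\[
\Phi(z_0,z)=|z_0|^2+s|z_0|^2\bigl(\varrho(z/z_0)-1\bigr).
\]
When $|z/z_0|$ is large, $\Phi=(1-s(M_2+1))|z_0|^2+sM_1|z|^2$. This formula extends $\Phi$ smoothly to $\CC^{1+d}\setminus\{0\}$, and its Hessian is positive definite for small $s$.

On a compact subset of $\{z_0=1\}$, the Hessian of $|z_0|^2(\varrho(z/z_0)-1)$ is bounded, and is uniformly positive definite in the $z$ directions. So the Hessian of $\Phi$ is positive definite there too when $s$ is small. Since $\Phi(ux)=|u|^2\Phi(x)$ for $u\in\CC$, it is then positive definite at every nonzero point. Thus $\Phi^{1/2}$ is a norm, and it is regular by Lemma~\ref{lem:examples}(ii). Let $\D'$ be its unit ball.

We have $\Phi(1,z)=1+s(\varrho(z)-1)$. Hence $Y=\{1\}\times\iota(U)$ meets $\partial\D'$ transversally, and $Y\cap\D'=\{1\}\times\iota(G)$. By Proposition~\ref{prop:FH}(ii), applied to $\D'$, the restriction homomorphism $\operatorname{res}:A(\D')\to A(G)$ has a bounded linear right inverse $\operatorname{ext}$. If $\pi$ is a contractive homomorphism of $A(G)$, then $\pi\circ\operatorname{res}$ is one of $A(\D')$, and
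\[
\|\pi\|_\cb\le\|\pi\circ\operatorname{res}\|_\cb\,\|\operatorname{ext}\|_\cb\le K(\D')\,\|\operatorname{ext}\| .\qedhere
\]
\end{proof}

\appendix
\section{The Leray measure}\label{app:leray}
We use the Chern--Levine--Nirenberg inequality \cite{CLN} in the following form. If $O\subset\CC^d$ is open, bounded, balanced and convex, and $u$ is smooth and plurisubharmonic on $2O$, then
\begin{equation}\label{eq:CLN}
\int_O(i\partial\bar\partial u)^d\le C_d\,\sup_{2O}|u|^d .
\end{equation}
The constant does not depend on $O$. Indeed, both sides are invariant under complex linear changes of variables, so by John's theorem we may assume that $O$ lies between the Euclidean balls of radii $1$ and $\sqrt d$. We then cover $O$ by boundedly many balls of radius $1/2$ centred in $O$, and apply the usual inequality to each.

\begin{proof}[Proof of Lemma~\ref{lem:leray}]
First consider a $C^\infty$ norm with strongly convex ball. Put $u=\log\|\cdot\|^2$. This function is plurisubharmonic, and $\partial u(\zeta)=\nu_\zeta$ on the unit sphere. The Cauchy--Leray formula \cite[Chapter~IV, Section~3]{Ran} states that, for polynomials $f$ and $\|z\|<1$,
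\[
f(z)=\int_{\|\zeta\|=1}\frac{f(\zeta)\,d\lambda(\zeta)}{(1-\nu_\zeta(z))^m},\qquad
\lambda=\frac{\partial u}{2\pi i}\wedge\Bigl(\frac i{2\pi}\partial\bar\partial u\Bigr)^{m-1}.
\]
The form $\partial u/2\pi i$ restricts to normalized arc length on each circle $\mathbb T\zeta$. So $\lambda$ is the rotation invariant lift of the positive measure $(\frac i{2\pi}\partial\bar\partial u)^{m-1}$ on projective space. Taking $f=1$ shows that its mass is $1$. Expanding the kernel gives \eqref{eq:leray}.

Now approximate the norm of $E$, uniformly on bounded sets, by such norms. For instance, use norms of the form $(\sum_i|\ell_i(z)|^{2l}+t|z|^{2l})^{1/2l}$, with finitely many functionals $\ell_i$ and $t>0$. Let $\lambda_j$ be the corresponding measures. Passing to a subsequence, we may assume that they converge weakly to a probability measure $\lambda$ on $S$. If $\zeta_j$ is a unit vector for the $j$th norm and $\zeta_j\to\zeta$, then its norming functional tends to $\nu_\zeta$, by uniqueness of the latter. So \eqref{eq:leray} passes to the limit.

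It remains to show that $\lambda\{\zeta:|1-\nu_z(\zeta)|\le t\}\le Ct^m$ for $z\in S$ and $0<t<1/4$; the estimate for $\rho$ follows on applying this to each $\gamma z$. Write such a point as $\zeta=\alpha(z+x)$, with $\alpha=\nu_z(\zeta)$ and $x\in\ker\nu_z$. Then $\|x-(\zeta-z)\|\le2t$. By \eqref{eq:disc}, for a suitable constant $C_1$, the vector $x$ lies in
\[
O=\{y\in\ker\nu_z:\|z+sy\|<1+C_1t\text{ for all complex }|s|\le2\}.
\]
This set is open in $\ker\nu_z$, bounded, balanced and convex. On $2O$ we have $0\le\log\|z+y\|^2\le2C_1t$. For large $j$, the corresponding function for the $j$th norm is therefore bounded in modulus by $3C_1t$ on $2O$. By \eqref{eq:CLN} with $d=m-1$, the open set
\[
\{\alpha(z+y):y\in O,\ |\alpha-1|<2t\}
\]
has $\lambda_j$-measure at most $Ct^{m-1}\cdot t$. The factor $t$ accounts for the restriction on the argument of $\alpha$. Since the set is open, the same bound holds for $\lambda$.
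\end{proof}

\section{The star product}\label{app:star}
Let $\mathcal E,\Pp,\Pp'$ be Hilbert spaces, and let
\[
\Theta=\begin{pmatrix}a&b\\c&d\end{pmatrix}\ \text{on }\mathcal E\oplus\Pp,\qquad
\Sigma=\begin{pmatrix}Z&b'\\c'&d'\end{pmatrix}\ \text{on }\Pp\oplus\Pp'
\]
be contractions with $\|Z\|<1$. Their \emph{star product} \cite{Red} is the operator on $\mathcal E\oplus\Pp'$ given by
\begin{equation}\label{eq:star}
\Theta\star\Sigma=(0\oplus d')+(I\oplus c')\,\Theta\,\bigl(I-(0\oplus Z)\Theta\bigr)^{-1}(I\oplus b').
\end{equation}
Its upper left corner is
\begin{equation}\label{eq:corner}
a+bZ(I-dZ)^{-1}c .
\end{equation}
The star product respects orthogonal decompositions of $\mathcal E,\Pp,\Pp'$ that reduce both factors. It also respects conjugation by unitaries on these three spaces.

\begin{lemma}\label{lem:star}
The star product has the following properties.
\begin{enumerate}
\item[(i)] $\Theta\star\Sigma$ is a contraction. It is unitary if $\Theta$ and $\Sigma$ are unitary.
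\item[(ii)] If $(\tilde\Theta,\tilde\Sigma)$ is a second such pair and $\|Z\|,\|\tilde Z\|\le\eps_0\le1/2$, then
\[
\|\Theta\star\Sigma-\tilde\Theta\star\tilde\Sigma\|\le(1-\eps_0)^{-2}\|\Theta-\tilde\Theta\|+9\|\Sigma-\tilde\Sigma\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:star}, $(\Theta\star\Sigma)(x,x')=(y,y')$ exactly when there are $p,p'\in\Pp$ with $\Theta(x,p)=(y,p')$ and $\Sigma(p',x')=(p,y')$. Adding the inequalities
\[
\|y\|^2+\|p'\|^2\le\|x\|^2+\|p\|^2,\qquad\|p\|^2+\|y'\|^2\le\|p'\|^2+\|x'\|^2
\]
shows that the product is a contraction, and that it is an isometry if both factors are. The unitary case follows because $(\Theta\star\Sigma)^*=\Theta^*\star\Sigma^*$.

(ii) Put $Z_0=0\oplus Z$. The identity
\[
\Theta(I-Z_0\Theta)^{-1}-\tilde\Theta(I-Z_0\tilde\Theta)^{-1}=(I-\Theta Z_0)^{-1}(\Theta-\tilde\Theta)(I-Z_0\tilde\Theta)^{-1}
\]
gives the first term. Changing $d'$, $c'$, $b'$ and $Z$ in \eqref{eq:star}, one at a time, costs at most $1$, $2$, $2$ and $4$ times $\|\Sigma-\tilde\Sigma\|$, respectively.
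\end{proof}

\end{document}
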